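\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\W}{\mathcal W}

\begin{document}

\title[Weyl curvature of constant length]{Rigidity of four-dimensional Einstein manifolds with Weyl curvature of constant length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed oriented $4$-dimensional Einstein manifold with scalar curvature $S\geq0$. We prove that if the self-dual Weyl tensor $W_+$ has constant length, then it is parallel. Hence $M$ is either anti-self-dual or, up to a double cover, a K\"ahler--Einstein del Pezzo surface. For the whole Weyl tensor, we prove that if $S>0$ and $|W|^2$ is a constant not larger than $S^2$, then $M$ is a finite quotient of $\mathbb S^4$, $\mathbb{CP}^2$ or $\mathbb S^2\times\mathbb S^2$. Thus the first three constant values of $|W|^2/S^2$ are $0$, $\frac1{24}$ and $\frac1{12}$, and no value lies in $(\frac1{12},1]$.
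\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M,g)$ of dimension $4$ is called {\it Einstein} if
\begin{equation}\label{einstein}
\mathrm{Ric}=\frac S4\,g,
\end{equation}
in which case the scalar curvature $S$ is constant. If $M$ is oriented, its curvature operator then preserves the splitting $\Lambda^2=\Lambda^+\oplus\Lambda^-$ and acts on $\Lambda^\pm$ as $W_\pm+\frac S{12}I$. The trace-free endomorphisms $W_+$ and $W_-$ are the self-dual and the anti-self-dual Weyl tensors. We use the norms
\[
|W_\pm|^2=\tr(W_\pm^2),\qquad |W|^2=|W_+|^2+|W_-|^2,
\]
so that $|W_+|^2=S^2/24$ on a K\"ahler surface. All manifolds in this paper are connected.

In dimension four, weak forms of homogeneity force an Einstein metric to be locally symmetric. Jensen \cite{J} proved this for homogeneous metrics, and Sekigawa and Vanhecke \cite{SV} for $2$-stein metrics with volume-preserving geodesic symmetries. Derdzi\'nski \cite{D2} showed that it is enough for the eigenvalues of the curvature operator to be constant. This is a condition on the four functions $|W_\pm|^2$ and $\det W_\pm$.

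For minimal hypersurfaces of spheres, one expects the constancy of the length of the second fundamental form to imply that of all its eigenvalues. This is the strong form of Chern's conjecture. It was proved for closed hypersurfaces of $\mathbb S^4$ by Chang \cite{Ch}, after the work of Peng and Terng \cite{PT} and of de Almeida and Brito \cite{AB}. In higher dimensions there are gap theorems, for which we refer to \cite{LXXZ}. The intrinsic counterpart is the following

\medskip
\noindent{\bf Problem}: Let $(M,g)$ be a closed oriented $4$-dimensional Einstein manifold.

(a) If $|W_+|$ is constant, must $W_+$ be parallel?

(b) If $|W|$ is constant, must $M$ be locally symmetric?
\medskip

The hypothesis in (b) says that the curvature tensor has constant length. Such metrics are the four-dimensional {\it super-Einstein} metrics, which occur in the work of Gray and Willmore \cite{GW} on mean value theorems and of Boeckx and Vanhecke \cite{BV} on unit tangent bundles.

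When $S>0$, Gursky and LeBrun \cite{GL} proved that either $W_+\equiv0$ or $\int_M|W_+|^2\geq\int_MS^2/24$, with equality only if $W_+$ is parallel (see also \cite{G}). This answers (a) if $|W_+|^2\leq S^2/24$. Combined with Hitchin's classification of the half conformally flat case \cite[Theorem 13.30]{B}, it answers (b) if $|W|^2\leq S^2/12$. It gives no information on larger values.

Our first theorem solves (a) for all $S\geq0$, with no bound on $|W_+|$. It needs only the equation $\delta W_+=0$, which holds on every Einstein manifold, and it allows $S$ to be nonconstant.

\begin{theorem}\label{thm1}
Let $(M,g)$ be a closed oriented $4$-dimensional Riemannian manifold with $\delta W_+=0$. Suppose that $|W_+|$ is a positive constant and that $S\geq-2\sqrt6\,|W_+|$. Then $W_+$ is parallel, $S\equiv\pm2\sqrt6\,|W_+|$, and $M$ or a double cover of $M$ is K\"ahler.
\end{theorem}

\begin{cor}\label{cor1}
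Let $(M,g)$ be a closed oriented $4$-dimensional Einstein manifold with $S\geq0$. Then $|W_+|$ is constant if and only if either $W_+\equiv0$, or $S>0$ and $M$ or a double cover of $M$ is a K\"ahler--Einstein surface with its complex orientation.
\end{cor}

Theorem \ref{thm1} also solves (b) for K\"ahler--Einstein surfaces, except for those of general type with $c_1^2>2c_2$.

\begin{cor}\label{cor2}
Let $(M,g)$ be a compact K\"ahler--Einstein surface whose curvature tensor has constant length. If $S\geq0$, or if the signature of $M$ is nonpositive, then $M$ is locally symmetric. In particular, the curvature tensor of a Ricci-flat K\"ahler metric on a K3 surface never has constant length.
\end{cor}

For general metrics, (b) is harder than (a), since $|W_+|$ and $|W_-|$ may vary separately. Our second theorem enlarges the range $|W|^2\leq S^2/12$ by a factor of twelve.

\begin{theorem}\label{thm2}
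Let $(M,g)$ be a complete $4$-dimensional Einstein manifold with $S>0$. If $|W|^2$ is constant and $|W|^2\leq S^2$, then, up to scaling, $M$ is isometric to a finite quotient of $\mathbb S^4$, $\mathbb{CP}^2$ or $\mathbb S^2\times\mathbb S^2$ with its standard metric.
\end{theorem}

To prove Theorem \ref{thm1}, we apply the maximum principle to $\tr(W_+^3)$. The Laplacian of a cubic trace was used for the second fundamental form by Peng and Terng \cite{PT}, and for the Ricci tensor of a four-dimensional soliton by Cheng and Zhou \cite{CZ}. As in those papers, there are only three eigenvalues to consider, so the quartic trace can be eliminated. The equation $\delta W_+=0$ then reduces all first order terms to quadratic forms in three tangent vectors.

The proof of Theorem \ref{thm2} rests on Inequality \eqref{key}, a pointwise inequality that involves only $W$ and $\nabla W$. We obtain it by comparing the Laplacian of $\tr(W^3)$ with the Bochner formula for $\nabla W$ of Catino and Mastrolia \cite{CM}. It shows that, unless $W$ is parallel, $W_+$ and $W_-$ have everywhere the algebraic type of the self-dual Weyl tensor of a K\"ahler surface with $S>0$. That type was derived from $\det W_+>0$ by Wu \cite{Wu} and LeBrun \cite{L}, and from the simplicity of the largest eigenvalue of $W_+$ by Catino and Dameno \cite{CD}. Here no assumption on the individual eigenvalues is made.

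\begin{remark}
We do not solve the Problem in full. Our arguments leave (a) open when $S<0$ and $0<|W_+|^2<S^2/24$. Apart from Corollary \ref{cor2}, they leave (b) open when $S\leq0$ or $|W|^2>S^2$. We do not claim that the bound $S^2$ is optimal.
\end{remark}

\section{The self-dual Weyl tensor}

\subsection{Notations and basic formulas}

Let $(M,g)$ be an oriented $4$-dimensional Riemannian manifold with $\delta W_+=0$, and write $\W=W_+$. By reversing the orientation, the formulas below also apply to $W_-$ when $\delta W_-=0$. We put $\Delta=\tr\nabla^2$.

Fix a point of $M$ and an orthonormal basis $\{e_a\}_{a=1}^4$ of its tangent space. Choose orthogonal eigenforms $\omega_1,\omega_2,\omega_3\in\Lambda^+$ of $\W$, of length $\sqrt2$, with eigenvalues $\lambda_1,\lambda_2,\lambda_3$. They define anticommuting complex structures by $\omega_i=g(J_i\cdot,\cdot)$. After changing a sign, we may assume that $J_1J_2=J_3$. Endomorphisms of $\Lambda^+$ are written as matrices in this basis. Since $\lambda_1+\lambda_2+\lambda_3=0$, we have
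\begin{equation}\label{newton}
\tr(\W^4)=\tfrac12|\W|^4,\qquad(\lambda_i-\lambda_j)^2=2|\W|^2-3\lambda_k^2
\end{equation}
whenever $\{i,j,k\}=\{1,2,3\}$.

We recall Derdzi\'nski's Weitzenb\"ock formula (\cite{D1}; see also \cite[16.73]{B}):
\begin{equation}\label{weitz}
\Delta\W=\frac S2\W-6\W^2+2|\W|^2I.
\end{equation}
It implies
\begin{equation}\label{simons}
\frac12\Delta|\W|^2=|\nabla\W|^2+\frac S2|\W|^2-6\tr(\W^3).
\end{equation}

Let $R_{ab}=\nabla^2_{e_a,e_b}-\nabla^2_{e_b,e_a}$ and $\mu_k=\lambda_k+\frac S{12}$. If $g$ is Einstein, the self-dual part of the skew endomorphism $R_{ab}$ of $TM$ is $-\frac12\sum_k\mu_k\omega_k(e_a,e_b)J_k$. Its anti-self-dual part commutes with every $J_k$. Therefore $R_{ab}$ acts on an endomorphism $Y$ of $\Lambda^+$ by
\begin{equation}\label{curv}
R_{ab}Y=-\sum_k\mu_k\,\omega_k(e_a,e_b)\,[L_k,Y].
\end{equation}
Here $L_k$ corresponds to $\frac12[J_k,\cdot\,]$. For example, $L_1\omega_1=0$, $L_1\omega_2=\omega_3$ and $L_1\omega_3=-\omega_2$.

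\subsection{The covariant derivative}

At the chosen point, define the tangent vectors
\[
X_{ij}=\sum_a(\nabla_a\W)_{ij}\,e_a,\qquad v_1=J_1X_{23},\quad v_2=J_2X_{31},\quad v_3=J_3X_{12}.
\]
The equation $\delta\W=0$ reads $\sum_iJ_iX_{ij}=0$ for each $j$. Applying $J_j$ gives
\begin{equation}\label{bianchi}
X_{11}=v_3-v_2,\qquad X_{22}=v_1-v_3,\qquad X_{33}=v_2-v_1.
\end{equation}
We introduce the smooth function
\[
C=\sum_a\tr\big(\W\,(\nabla_a\W)^2\big).
\]
Then
\begin{equation}\label{GC}
|\nabla\W|^2=\sum_i\big(|X_{ii}|^2+2|v_i|^2\big),\qquad
C=\sum_i\lambda_i\big(|X_{ii}|^2-|v_i|^2\big).
\end{equation}

Let $\rho=|\W|$. There is an angle $\theta$, which is arbitrary if $\rho=0$, such that
\[
\lambda_i=\sqrt{\tfrac23}\,\rho\cos\theta_i,\qquad\theta_i=\theta-\tfrac{2\pi}3(i-1).
\]
Put $\gamma=\cos3\theta$ and $\sigma=\sin3\theta$, and define tangent vectors $w,p,q$ by
\begin{equation}\label{wpq}
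v_i=\tfrac1{\sqrt3}\,w+\sqrt{\tfrac23}\,(\cos\theta_i\,p+\sin\theta_i\,q),\qquad i=1,2,3.
\end{equation}
These choices are made at one point only. No smoothness of the eigenforms is needed.

\begin{lemma}\label{first}
With the above notation,
\begin{align}
\sqrt6\,\tr(\W^3)&=\rho^3\gamma,\label{a1}\\
\nabla\rho^2&=2\sqrt3\,\rho\,q,\label{a2}\\
|\nabla\W|^2&=2|w|^2+5|p|^2+5|q|^2,\label{a3}\\
\sqrt6\,C&=\rho\big[4\gamma(|q|^2-|p|^2)-8\sigma\langle p,q\rangle-2\sqrt2\langle w,p\rangle\big].\label{a4}
\end{align}
Where $\rho>0$, the function $\gamma$ is smooth and
\begin{equation}\label{a5}
\rho\nabla\gamma=-3\sqrt3\,\sigma p.
\end{equation}
\end{lemma}

\begin{proof}
The change of variables \eqref{wpq} is orthogonal, and
\[
\sum_i\cos^3\theta_i=-\sum_i\cos\theta_i\sin^2\theta_i=\tfrac34\gamma,\qquad
\sum_i\cos^2\theta_i\sin\theta_i=\tfrac34\sigma.
\]
This gives \eqref{a1}. By \eqref{bianchi},
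\[
X_{ii}=\sqrt2\,(\cos\theta_i\,q-\sin\theta_i\,p).
\]
Now \eqref{a2} follows from $\nabla\rho^2=2\sum_i\lambda_iX_{ii}$, and \eqref{a3} follows from \eqref{GC}. Next, writing $Z=\gamma(|q|^2-|p|^2)-2\sigma\langle p,q\rangle$, we find
\[
\sqrt6\sum_i\lambda_i|X_{ii}|^2=3\rho Z,\qquad
\sqrt6\sum_i\lambda_i|v_i|^2=\rho\big(-Z+2\sqrt2\langle w,p\rangle\big).
\]
Their difference is \eqref{a4}. Finally,
\[
\nabla(\rho^3\gamma)=3\sqrt6\sum_i\lambda_i^2X_{ii}=3\sqrt3\,\rho^2(\gamma q-\sigma p),
\]
which together with \eqref{a2} gives \eqref{a5}.
\end{proof}

The identity in the next lemma is due to Catino and Mastrolia \cite{CM}. We derive it in our notation because its exact constants matter later.

\begin{lemma}\label{second}
If $g$ is Einstein, then
\begin{align}
\frac12\Delta|\nabla\W|^2&=|\nabla^2\W|^2+\frac{13}{12}S|\nabla\W|^2-20C,\label{bochner}\\
|\nabla^2\W|^2&\geq\frac52\Big(\rho^4-S\tr(\W^3)+\frac{S^2}{24}\rho^2\Big).\label{hess}
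\end{align}
\end{lemma}

\begin{proof}
The curvature tensor is divergence free. Commuting derivatives therefore gives
\[
\Delta\nabla_a\W=\nabla_a\Delta\W+\frac S4\nabla_a\W+2\sum_bR_{ba}\nabla_b\W,
\]
where $R_{ba}$ acts as in \eqref{curv}. By \eqref{weitz}, $\langle\nabla\Delta\W,\nabla\W\rangle=\frac S2|\nabla\W|^2-12C$. Hence
\begin{equation}\label{b1}
\frac12\Delta|\nabla\W|^2=|\nabla^2\W|^2+\frac{3S}4|\nabla\W|^2-12C+8\sum_k\mu_kE_k,
\end{equation}
where $X=(X_{ij})$ and
\[
E_k=-\frac14\sum_{i,j}\big\langle J_k[L_k,X]_{ij},X_{ij}\big\rangle.
\]
The entries $11$, $12$, $13$, $22$, $33$, $23$ of the symmetric matrix $[L_1,X]$ are, in this order,
\[
0,\quad-X_{13},\quad X_{12},\quad-2X_{23},\quad2X_{23},\quad X_{22}-X_{33}.
\]
Using \eqref{bianchi} and $J_1J_3=-J_2$, we obtain
\begin{align*}
E_1&=-\langle J_1X_{12},X_{13}\rangle+\langle J_1X_{23},X_{22}-X_{33}\rangle\\
&=\langle v_2,v_3\rangle+\langle v_1,2v_1-v_2-v_3\rangle.
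\end{align*}
Cyclic permutations give $E_2$ and $E_3$. By \eqref{bianchi}, \eqref{GC} and $\sum_i\lambda_i=0$,
\begin{align*}
\sum_kE_k&=\sum_{\rm cyc}\big(2|v_1|^2-\langle v_2,v_3\rangle\big)=\frac12|\nabla\W|^2,\\
\sum_k\lambda_kE_k&=2\sum_{\rm cyc}\lambda_1\big(|v_1|^2+\langle v_2,v_3\rangle\big)=-C.
\end{align*}
So the last term of \eqref{b1} equals $\frac S3|\nabla\W|^2-8C$, and \eqref{bochner} follows.

To prove \eqref{hess}, we keep only the trace part and the skew part of $\nabla^2\W$:
\[
|\nabla^2\W|^2\geq\frac14|\Delta\W|^2+\frac14\sum_{a,b}|R_{ab}\W|^2.
\]
Let $N=\rho^4-S\tr(\W^3)+\frac{S^2}{24}\rho^2$. From \eqref{weitz}, \eqref{curv} and \eqref{newton},
\[
|\Delta\W|^2=6N,\qquad
\frac14\sum_{a,b}|R_{ab}\W|^2=2\sum_k\mu_k^2(2\rho^2-3\lambda_k^2)=N.
\]
This proves \eqref{hess}.
\end{proof}

\section{Rigidity of $4$-dimensional Einstein manifolds}

We keep the notation of Section 2 and begin with the Laplacian of the cubic trace.

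\begin{proposition}\label{cubic}
Let $(M,g)$ be an oriented $4$-dimensional Riemannian manifold with $\delta W_+=0$. Then

(i) $\displaystyle\Delta\tr(\W^3)=\frac{3S}2\tr(\W^3)-3\rho^4+6C$.

(ii) For every constant $\alpha$, at the points where $\rho>0$,
\begin{align}\label{alpha}
\frac1{3\rho}\Delta\big(\rho^3(\gamma-\alpha)\big)
={}&(\gamma-\alpha)\Big(\frac S2\rho^2+8|q|^2\Big)-\sqrt6\,\rho^3(1-\alpha\gamma)\\
&-(8\gamma+5\alpha)|p|^2-16\sigma\langle p,q\rangle-4\sqrt2\langle w,p\rangle-2\alpha|w|^2.\nonumber
\end{align}

(iii) If $\rho>0$ and $\gamma\equiv1$ on $M$, then $w=p=0$ at every point.
\end{proposition}

\begin{proof}
We have $\Delta\tr(\W^3)=3\tr(\W^2\Delta\W)+6C$. So (i) follows from \eqref{weitz} and \eqref{newton}. By \eqref{simons} and Lemma \ref{first},
\begin{align*}
\Delta\rho^3&=\tfrac32\rho\,\Delta\rho^2+3\rho|\nabla\rho|^2\\
&=3\rho\Big(2|w|^2+5|p|^2+8|q|^2+\frac S2\rho^2-\sqrt6\,\rho^3\gamma\Big).
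\end{align*}
Combining this with (i), \eqref{a1} and \eqref{a4} gives (ii). If $\gamma\equiv1$, then (ii) with $\alpha=1$ becomes
\[
0=-2|w+\sqrt2\,p|^2-9|p|^2,
\]
which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\rho$ is a positive constant, so $q=0$ everywhere. Let $\kappa=S/(2\sqrt6\,\rho)$. Formula \eqref{simons} and Proposition \ref{cubic}(i) become
\begin{equation}\label{t1}
|\nabla\W|^2=\sqrt6\,\rho^3(\gamma-\kappa),\qquad
\frac{\rho^3}{\sqrt6}\Delta\gamma=3\rho^4(\kappa\gamma-1)+6C.
\end{equation}
The hypothesis and the first equation give $-1\leq\kappa\leq\gamma\leq1$. Let $x$ be a minimum point of $\gamma$.

Suppose that $-1<\gamma(x)<1$. Then $\sigma\neq0$ at $x$, so $p=0$ by \eqref{a5} and $C=0$ by \eqref{a4}. Since $\kappa\gamma<1$ at $x$, \eqref{t1} gives $\Delta\gamma(x)<0$. This is impossible at a minimum.

If $\gamma(x)=1$, then $\gamma\equiv1$. Proposition \ref{cubic}(iii) and \eqref{a3} give $\nabla\W=0$.

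If $\gamma(x)=-1$, let $u=1+\gamma\geq0$. We have $|\nabla\W|^2\leq\sqrt6\,\rho^3u$ and $C\leq\rho|\nabla\W|^2$. Thus \eqref{t1} implies $\Delta u\leq36\rho u$. As $u(x)=0$, the strong maximum principle gives $u\equiv0$. Again $\nabla\W=0$.

In both cases \eqref{t1} gives $\kappa\equiv\gamma\equiv\pm1$, and $\W$ has exactly one simple eigenvalue. The corresponding line subbundle of $\Lambda^+$ is parallel. On $M$ or on a double cover it has a section of length $\sqrt2$, and this section is a K\"ahler form.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
On a K\"ahler--Einstein surface, $W_+$ is parallel and $|W_+|^2=S^2/24$. Corollary \ref{cor1} follows from this fact and Theorem \ref{thm1}.

In Corollary \ref{cor2}, the same fact shows that $|W_-|$ is constant. The signature $\tau$ satisfies
\[
12\pi^2\tau=\Big(\frac{S^2}{24}-|W_-|^2\Big)\mathrm{vol}(M).
\]
So either hypothesis implies $S\geq-2\sqrt6\,|W_-|$. If $W_-\neq0$, Theorem \ref{thm1} for the opposite orientation shows that $W_-$ is parallel. Hence $M$ is locally symmetric. A locally symmetric Ricci-flat metric is flat, and a K3 surface has no flat metric. This gives the last assertion.
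\end{proof}

We turn to the whole Weyl tensor. The quantities of Section 2 that belong to $W_\pm$ now carry the subscript $\pm$, and $|\nabla W|^2=|\nabla W_+|^2+|\nabla W_-|^2$.

\begin{lemma}\label{keylemma}
Let $(M,g)$ be an oriented $4$-dimensional Einstein manifold with $|W|^2\equiv1$, and let $\kappa=S/(2\sqrt6)$. Then at every point
\begin{equation}\label{budget}
|\nabla W|^2=\sqrt6\,\big(\rho_+^3\gamma_++\rho_-^3\gamma_--\kappa\big)
\end{equation}
and
\begin{equation}\label{key}
38(C_++C_-)+\frac{\kappa}{\sqrt6}|\nabla W|^2\geq\frac{23}2\big(\rho_+^4+\rho_-^4-\kappa^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $G=|\nabla W|^2$, $T=\tr(W_+^3)+\tr(W_-^3)$ and $F=\rho_+^4+\rho_-^4$. Adding \eqref{simons} for $W_+$ and $W_-$ gives $G=6T-\frac S2$, which is \eqref{budget}. By Proposition \ref{cubic}(i),
\[
\frac12\Delta G=3\Delta T=\frac92ST-9F+18(C_++C_-).
\]
By Lemma \ref{second},
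\[
\frac12\Delta G\geq\frac52\Big(F-ST+\frac{S^2}{24}\Big)+\frac{13}{12}SG-20(C_++C_-).
\]
We compare these two formulas and substitute $T=\frac G6+\frac S{12}$. The result is
\begin{align*}
38(C_++C_-)&\geq\frac{23}2F-7ST+\frac5{48}S^2+\frac{13}{12}SG\\
&=\frac{23}2F-\frac{23}{48}S^2-\frac1{12}SG.
\end{align*}
This is \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Myers' theorem, we may pass to the universal cover and assume that $M$ is closed, simply connected and oriented. The only such symmetric spaces of dimension four with a positive Einstein metric are $\mathbb S^4$, $\mathbb{CP}^2$ and $\mathbb S^2\times\mathbb S^2$. So it suffices to prove that $\nabla W=0$.

We may assume that $W\neq0$ and scale $g$ so that $\rho_+^2+\rho_-^2=1$. The hypothesis becomes $\kappa\geq1/\sqrt{24}>0.204$. If $\kappa\geq1$, then \eqref{budget} already gives $\nabla W=0$. From now on we assume that $\kappa<1$.

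\medskip
\noindent{\it Step 1. $W_-$ has no zeros and $\gamma_-\equiv1$.}

Suppose that this is false. If $W_-$ has a zero, let $x$ be such a point and take $\theta_-=\pi/3$ there, so that $\gamma_-(x)=-1$. Otherwise let $x$ be a minimum point of $\gamma_-$, so that $\gamma_-(x)<1$. In this step all quantities are evaluated at $x$, and we write $a=\rho_+$ and $b=\rho_-$.

We first show that there is a number $e\geq0$ such that
\begin{equation}\label{e}
\sqrt6\,C_-\leq be,\qquad
|\nabla W_+|^2+5|q_-|^2+e\leq\sqrt6\,(a^3\gamma_+-b^3-\kappa).
\end{equation}
If $\gamma_-=-1$, take $e=2|w_-|^2+5|p_-|^2$. By \eqref{a4},
\[
be-\sqrt6\,C_-=b\big(4|q_-|^2+|\sqrt2\,w_-+p_-|^2\big)\geq0.
\]
The second relation in \eqref{e} is then an equality, by \eqref{a3} and \eqref{budget}.

If $-1<\gamma_-<1$, take $e=0$. Here $b>0$, and $p_-=0$ by \eqref{a5}. With $\alpha=\gamma_-(x)$, the function $\rho_-^3(\gamma_--\alpha)$ has a minimum at $x$. So \eqref{alpha} gives
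\[
0\leq-\sqrt6\,b^3(1-\gamma_-^2)-2\gamma_-|w_-|^2.
\]
It follows that $\gamma_-<0$ and
\[
2|w_-|^2\geq\sqrt6\,b^3\,\frac{1-\gamma_-^2}{|\gamma_-|}\geq\sqrt6\,b^3(1+\gamma_-).
\]
Subtracting this from \eqref{budget} gives the second relation in \eqref{e}. The first holds because $\sqrt6\,C_-=4b\gamma_-|q_-|^2\leq0$.

Thus \eqref{e} holds in both cases, and in both cases $\gamma_-<0$. The second relation in \eqref{e} also shows that
\begin{equation}\label{range}
\gamma_+>0,\qquad\kappa\leq a^3-b^3.
\end{equation}

Next we estimate $C_+$. Since $\rho_+^2+\rho_-^2$ is constant, \eqref{a2} gives $aq_++bq_-=0$. Hence
\begin{equation}\label{q}
|q_+|^2=b^2\big(|q_+|^2+|q_-|^2\big).
\end{equation}
Put $m=\max\{b,\frac14\}$ and $\ell=m/\gamma_+$. Then $1/\ell\leq4\gamma_+$, and therefore
\begin{align*}
-2\sqrt2\langle w_+,p_+\rangle&\leq2\ell|w_+|^2+4\gamma_+|p_+|^2,\\
-8\sigma_+\langle p_+,q_+\rangle&\leq5\ell|p_+|^2+\frac{16\sigma_+^2}{5\ell}|q_+|^2.
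\end{align*}
We insert these inequalities in \eqref{a4} and use $a\leq1$ to get
\[
\sqrt6\,C_+\leq\ell\big(2|w_+|^2+5|p_+|^2\big)+\Big(4\gamma_++\frac{16\sigma_+^2}{5\ell}\Big)|q_+|^2.
\]
Since $\gamma_+^2\sigma_+^2\leq\frac14$ and $b\leq m\leq1$, we have
\[
b^2\Big(4\gamma_++\frac{16\sigma_+^2}{5\ell}\Big)
\leq\frac{m^2}{\gamma_+}\Big(4+\frac4{5m}\Big)\leq5\ell.
\]
By \eqref{q}, it follows that $\sqrt6\,C_+\leq\ell\big(|\nabla W_+|^2+5|q_-|^2\big)$. Together with \eqref{e} and $b\leq\ell$, this gives
\[
C_++C_-\leq\frac m{\gamma_+}(a^3\gamma_+-b^3-\kappa)\leq m(a^3-b^3-\kappa).
\]
Moreover, $|\nabla W|^2\leq\sqrt6\,(a^3-\kappa)$ by \eqref{budget}, because $\gamma_-<0$. Inequality \eqref{key} now yields
\[
38m(a^3-b^3-\kappa)+\kappa(a^3-\kappa)\geq\frac{23}2(a^4+b^4-\kappa^2).
\]
In view of \eqref{range}, this contradicts Proposition \ref{ineq} in the Appendix. Step 1 is proved.

\medskip
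\noindent{\it Step 2. $W$ is parallel.}

By Step 1 for both orientations, $\rho_\pm>0$ and $\gamma_\pm\equiv1$. Proposition \ref{cubic}(iii) gives $w_\pm=p_\pm=0$. By \eqref{a2} and \eqref{a3},
\begin{equation}\label{radial}
|\nabla W_\pm|^2=\tfrac53|\nabla\rho_\pm|^2.
\end{equation}
A critical point of $\rho_+$ is also a critical point of $\rho_-$. At such a point $\nabla W=0$ and $C_\pm=0$. There \eqref{budget} and \eqref{key} give
\[
\rho_+^4+\rho_-^4\leq\kappa^2=(\rho_+^3+\rho_-^3)^2.
\]
On the other hand,
\[
(\rho_+^4+\rho_-^4)(\rho_+^2+\rho_-^2)-(\rho_+^3+\rho_-^3)^2=\rho_+^2\rho_-^2(\rho_+-\rho_-)^2.
\]
So $\rho_+=\rho_-=1/\sqrt2$ at every critical point of $\rho_+$, in particular at its maximum and at its minimum. Hence $\rho_\pm$ are constant, and \eqref{radial} gives $\nabla W=0$.
\end{proof}

\begin{remark}
For a closed Einstein $4$-manifold with constant $|W|$, the Gauss--Bonnet formula reads $8\pi^2\chi(M)=\big(|W|^2+\frac{S^2}{24}\big)\mathrm{vol}(M)$. Normalize the metric by $\mathrm{Ric}=3g$. Theorem \ref{thm2} then says that such a manifold is locally symmetric whenever $\mathrm{vol}(M)\geq\frac1{50}\chi(M)\,\mathrm{vol}(\mathbb S^4)$.
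\end{remark}

\section{Appendix}

Here we prove the elementary inequality used in Step 1 of the proof of Theorem \ref{thm2}.

\begin{proposition}\label{ineq}
Let $a,b\geq0$ satisfy $a^2+b^2=1$, and let $m=\max\{b,\frac14\}$. If $0.204\leq\kappa\leq a^3-b^3$ and $\kappa<1$, then
\[
38m(a^3-b^3-\kappa)+\kappa(a^3-\kappa)<\frac{23}2(a^4+b^4-\kappa^2).
\]
\end{proposition}

\begin{proof}
The hypotheses imply $a^3>\kappa$. Suppose first that $b\leq\frac14$. Then the left side is at most $\frac{21}2(a^3-\kappa)$. Since $a^2+\kappa>1$, the right side is at least
\[
\frac{23}2(a^2-\kappa)(a^2+\kappa)\geq\frac{23}2(a^3-\kappa).
\]
This proves the inequality in this case.

Now suppose that $b>\frac14$. The right side minus the left side is
\[
f(\kappa)=\frac{23}2-23b^2+61b^4+38\kappa b-\frac{21}2\kappa^2-(38b+\kappa)a^3.
\]
This function is concave in $\kappa$, so it suffices to check the two endpoints. At $\kappa_1=a^3-b^3$ we have $\kappa_1^2\leq a^4$ and $\kappa_1\leq1$. Hence
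\[
f(\kappa_1)=\frac{23}2(a^4+b^4-\kappa_1^2)-\kappa_1b^3\geq\frac{23}2b^4-b^3>0.
\]
At the other endpoint we use $(a-0.9)^2\geq0$, which gives
\[
1.8\,a^3\leq(1-b^2)(1.81-b^2).
\]
Expanding and rounding the coefficients down, we obtain $1.8\,f(0.204)\geq h(b)$, where
\[
h(b)=19.54-54.83\,b-40.83\,b^2+106.78\,b^3+109.59\,b^4-38\,b^5.
\]
The polynomial $h$ is convex on $[\frac14,1]$, since there
\[
h''(b)=(640.68\,b-81.66)+b^2(1315.08-760\,b)>0.
\]
Direct substitution gives $h(0.436)>0.084$ and $|h'(0.436)|<0.073$. As $h$ lies above its tangent line at $0.436$, we conclude that
\[
h(b)>0.084-0.073\,|b-0.436|>0\qquad\text{for }\tfrac14\leq b\leq1.
\]
Thus $f(0.204)>0$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S. C. de Almeida and F. G. B. Brito, {\it Closed $3$-dimensional hypersurfaces with constant mean curvature and constant scalar curvature}, Duke Math. J. {\bf 61} (1990), 195--206.

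\bibitem{B} A. L. Besse, {\it Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{BV} E. Boeckx and L. Vanhecke, {\it Unit tangent sphere bundles with constant scalar curvature}, Czechoslovak Math. J. {\bf 51} (2001), 523--544.

\bibitem{CD} G. Catino and D. Dameno, {\it Conformal K\"ahler rigidity of Einstein four-manifolds}, arXiv:2607.21538.

\bibitem{CM} G. Catino and P. Mastrolia, {\it Bochner-type formulas for the Weyl tensor on four-dimensional Einstein manifolds}, Int. Math. Res. Not. (2020), 3794--3823.

\bibitem{Ch} S. Chang, {\it On minimal hypersurfaces with constant scalar curvatures in $S^4$}, J. Differential Geom. {\bf 37} (1993), 523--534.

\bibitem{CZ} X. Cheng and D. Zhou, {\it Rigidity of four-dimensional gradient shrinking Ricci solitons}, J. Reine Angew. Math. {\bf 802} (2023), 255--274.

\bibitem{D1} A. Derdzi\'nski, {\it Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. {\bf 49} (1983), 405--433.

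\bibitem{D2} A. Derdzi\'nski, {\it Einstein metrics in dimension four}, Handbook of differential geometry, Vol. I, North-Holland, Amsterdam, 2000, 419--707.

\bibitem{GW} A. Gray and T. J. Willmore, {\it Mean-value theorems for Riemannian manifolds}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 92} (1982), 343--364.

\bibitem{G} M. J. Gursky, {\it Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. {\bf 318} (2000), 417--431.

\bibitem{GL} M. J. Gursky and C. LeBrun, {\it On Einstein manifolds of non-negative sectional curvature}, Ann. Global Anal. Geom. {\bf 17} (1999), 315--328.

\bibitem{J} G. R. Jensen, {\it Homogeneous Einstein spaces of dimension four}, J. Differential Geom. {\bf 3} (1969), 309--349.

\bibitem{L} C. LeBrun, {\it Einstein manifolds, self-dual Weyl curvature, and conformally K\"ahler geometry}, Math. Res. Lett. {\bf 28} (2021), 127--144.

\bibitem{LXXZ} J. Li, H. Xu, Z. Xu and E. Zhao, {\it On Chern conjecture for complete minimal hypersurfaces with constant scalar curvature in spheres}, arXiv:2611.40480.

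\bibitem{PT} C.-K. Peng and C.-L. Terng, {\it Minimal hypersurfaces of spheres with constant scalar curvature}, Seminar on minimal submanifolds, Ann. of Math. Stud. {\bf 103}, Princeton Univ. Press, 1983, 177--198.

\bibitem{SV} K. Sekigawa and L. Vanhecke, {\it Volume-preserving geodesic symmetries on four-dimensional $2$-stein spaces}, Kodai Math. J. {\bf 9} (1986), 215--224.

\bibitem{Wu} P. Wu, {\it Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant}, Int. Math. Res. Not. (2021), 1043--1054.

\end{thebibliography}

\end{document}
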